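\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sv}{\mathsf v}
\newcommand{\sw}{\mathsf w}
\newcommand{\one}{\mathbf 1}
\newcommand{\llb}{\llbracket}
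\newcommand{\rrb}{\rrbracket}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\epsilon}{\varepsilon}

\title{The scaling limit of the 3D Ising level lines above a floor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The level lines of a surface above a floor have been described in detail for the
Solid-On-Solid model, an approximation of the 3D Ising interface. We derive their
scaling limit in the Ising model itself, at low temperature, in a cube of side $n$
with plus spins on the bottom face and minus spins on the other five. Let $m$ be the
inverse correlation length. We show that there are constants $\fa,\lambda_c>0$ such
that, if $\fa ne^{-mh}\to\lambda$, then layer $h$ has no macroscopic level line when
$\lambda<\lambda_c$. When $\lambda>\lambda_c$, its level line, rescaled by $n$, tends
in Hausdorff distance to a square whose corners are cut by a Wulff shape of size
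$1/\lambda$. Between consecutive level lines the spins converge locally to a Dobrushin
state. The proof also identifies the large deviation cost of macroscopic monolayers on
a Dobrushin interface.
\end{abstract}

\maketitle

\section{Introduction}

The Ising model in a finite set $\Lambda\subset\Z^3$, with boundary condition $\eta$,
is the law $\mu_\Lambda^\eta$ on configurations $\sigma:\Z^3\to\{\pm1\}$ that agree
with $\eta$ off $\Lambda$, given by
\[
\mu_\Lambda^\eta(\sigma)\propto
q^{\#\{\text{edges $vw$ meeting }\Lambda\,:\ \sigma_v\ne\sigma_w\}},
\qquad q=e^{-\beta}.
\]
Write sites as $(x,z)\in\Z^2\times\Z$, and refer to $\Z^2\times\{z\}$ as layer $z$.
Let $\omega^j$ be plus in the layers $z\le j$ and minus above them. We study
\[
\mu_n:=\mu^{\omega^0}_{Q_n\times\llb1,n\rrb},\qquad Q_n:=\llb1,n\rrb^2,
\]
in which the plus spins of layer $0$ form a floor. The \emph{level lines at height $h$}
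are the contours of the planar configuration in layer $h$, that is, the connected
components of the dual edges that separate opposite spins. By the Peierls bound, the
long ones are horizontal sections of the plus/minus interface.

For a square $R\subset\Z^2$, let $\mu_R^j$ and $\mu_R^+$ be the measures in the
cylinder $R\times\Z$ with boundary conditions $\omega^j$ and plus. Their limits as
$R\uparrow\Z^2$ are the Dobrushin state $\mu^j$ and the plus phase $\mu^+$. The inverse
correlation length is
\begin{equation}\label{eq:m}
m:=-\lim_{k\to\infty}\tfrac1k\log\Cov_{\mu^+}(\sigma_0,\sigma_{ke_3}).
\end{equation}
Proposition~\ref{prop:ldp} constructs a norm $\tau$ on $\R^2$, the \emph{step tension},
with the symmetries of the square. It is characterized as follows: under $\mu^0$, the
interface rises by one unit over a set close to $nE$ with probability
$e^{-nP_\tau(E)+o(n)}$, where $P_\tau(E)$ is the integral over $\partial E$ of $\tau$
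evaluated at the unit normal. The following shapes appear in our main result.

\begin{definition}
Let $\cW=\{p\in\R^2:p\cdot e\le\tau(e)\text{ for all }e\}$ be the Wulff shape of
$\tau$, and set
\[
\lambda_c:=2\tau(e_1)+|\cW|^{1/2}.
\]
For $\lambda\ge\lambda_c$, let $\cL(\lambda)$ be the union of the translates of
$\lambda^{-1}\cW$ that are contained in $Q:=[0,1]^2$. For $\lambda<\lambda_c$, let
$\cL(\lambda)=\emptyset$.
\end{definition}

\begin{theorem}\label{thm:1}
For every large enough $\beta$ there is a constant $\fa>0$ with the following property.
Let $\sigma\sim\mu_n$, and let $h_n$ be integers such that, along a sequence
$n\to\infty$,
\[
\fa\,n\,e^{-mh_n}\longrightarrow\lambda\in(0,\infty)\setminus\{\lambda_c\}.
\]
\begin{enumerate}[(a),leftmargin=*]
\item Fix a small $\epsilon>0$, and call a level line macroscopic if its diameter is at
least $\epsilon n$. The following holds with probability tending to one. If
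$\lambda<\lambda_c$, there is no macroscopic level line at height $h_n$. If
$\lambda>\lambda_c$, all macroscopic level lines at height $h_n$ lie within distance
$\epsilon n$ of $n\,\partial\cL(\lambda)$, and one of them is at Hausdorff distance at
most $\epsilon n$ from this curve.
\item Suppose that $\lambda e^{-mj}\neq\lambda_c$ for all $j\in\Z$, and for
$x\in(0,1)^2$ set
\[
u_\star(x):=\max\{j\in\Z:x\in\cL(\lambda e^{-mj})\}.
\]
If $x$ is on none of the curves $\partial\cL(\lambda e^{-mj})$ and $x_n/n\to x$, then
the law of $\sigma$, seen from the site $(x_n,h_n)$, converges weakly to the Dobrushin
state $\mu^{u_\star(x)}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Let $H=\lfloor m^{-1}\log(\fa n/\lambda_c)\rfloor$. Unless $\fa ne^{-mH}$ approaches an
endpoint of $[\lambda_c,e^m\lambda_c]$, the top macroscopic layer is exactly $H$. A new
layer appears discontinuously, with a shape that already touches all four sides. We
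show that $\tau(e_1+e_2)<2\tau(e_1)$, so $\cW$ is not a square. The lines at heights
$H,H-1,\ldots$ therefore merge along the sides and separate near the corners, where
their distances to the corner decrease geometrically with ratio $e^{-m}$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:1} is a law of large numbers. We do not address the fluctuations
around $\partial\cL(\lambda)$, nor the layer with $\lambda=\lambda_c$. We also do not
prove that $\tau$ agrees with the step free energy defined through boundary conditions
in \cite{MS95}. The argument requires no smoothness or strict convexity of $\tau$.
\end{remark}

\subsection{Motivation and related works}
The Solid-On-Solid (SOS) model replaces the Ising interface by a height function,
discarding overhangs and bulk bubbles. Bricmont, El Mellouki and Fr\"ohlich
\cite{BEF86} showed that a floor repels it to a logarithmic height. Caputo, Lubetzky,
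Martinelli, Sly and Toninelli located this height \cite{CLMST14} and then proved that
the level lines converge to nested Wulff-type shapes \cite{CLMST16}. Their shape theorem
is the model for Theorem~\ref{thm:1}. The shapes $\cL(\lambda)$ and the threshold
$\lambda_c$ go back to the work of Schonmann and Shlosman \cite{SS96} on the 2D Ising
model in a weak field. Chen and Lubetzky \cite{CL26} obtained the shape theorem for the
Discrete Gaussian model.

For SOS, attention has since moved to the fluctuations. Along the sides these have
order $n^{1/3}$ \cite{CKL24,CHKS26}. For the corners, Dembo, Lubetzky and Zeitouni
\cite{DLZ26} found the limit law of an effective model of ordered curves in a wedge,
with geometrically growing area tilts. All of this rests on a picture in which each
level line pays a step tension and gains an area term.

In the Ising model this picture had not been established, even at the macroscopic
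scale. Fr\"ohlich and Pfister \cite{FP87} proved that the height under $\mu_n$
diverges, and Holick\'y and Zahradn\'ik \cite{HZ93} sketched an approach to a
logarithmic bound. Gheissari and Lubetzky \cite{GL23} treated a soft floor, where only
the interface is constrained. For $\mu_n$, Chen, Gheissari and Lubetzky \cite{CGL24}
placed the typical height between $(1-\epsilon_\beta)\xi^{-1}\log n$ and
$\xi^{-1}\log n$, where $\xi$ is a connectivity rate for minus spins in the plus phase.
(They conjectured the upper bound to be sharp. The layers of Theorem~\ref{thm:1} lie
below it, since a straight column gives $\xi\le4\beta+O(q^6)$, whereas
$m=4\beta+q^2+O(q^4)$.) We know of no earlier result on the shape of these level lines.
Macroscopic monolayers on a Dobrushin interface were studied by Ioffe and Shlosman
\cite{IS08} in an SOS approximation.

Two features of SOS are missing in the Ising model. Level lines have no domain Markov
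property, as they interact with each other and with the sides through the bulk. Also,
the floor is not a constraint on the interface: it changes the weight of every
configuration through the bubbles that it forbids.

\subsection{Proof outline}
We never write down the law of a level line. Instead we cut and paste whole spin
configurations, by exchanging clusters between independent samples.
Section~\ref{sec:tools} shows that, where two samples have the same coarse height, this
costs only $e^{o(n)}$. Section~\ref{sec:tilt} integrates out the spins near the floor,
which turns the floor into an area tilt with geometric coefficients.
Section~\ref{sec:ldp} shows that the rate function of the coarse height is submodular
and local, and deduces that it is a sum of perimeters. Section~\ref{sec:pf} combines
these results in a reference measure that has only finitely many level lines. That
measure dominates $\mu_n$. For the opposite bound, a correlation inequality provides a
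thin strip along the sides in which the lower layers of $\mu_n$ are nearly in the plus
phase, and we exchange the two samples inside this strip. Thus the interaction of the
$\log n$ lower lines with each other and with the sides never has to be analyzed.

Cluster exchange is due to van den Berg \cite{vdB93} and Sheffield \cite{She05}. The
use of $L^1$ profiles and well-chosen sections comes from the Wulff construction; see
\cite{BIV00}. Lemma~\ref{lem:renewal} is a renewal argument of the type used in
\cite{BF85}, and its expansion of $m$ agrees with the classical series \cite{TF75}.
Lemma~\ref{lem:influence} combines duplicated variables \cite{Leb74} with the wall free
energy of \cite{FP87}. In Section~\ref{sec:ldp} we use the convexity of submodular
functionals, as in \cite{CGL10}, and van Beijeren's reflection \cite{vB75}.

\section{Tools: typical configurations and cluster exchange}\label{sec:tools}

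Throughout, $\beta$ is large and fixed, and $c,C$ are absolute constants. The constants
$c_\beta,C_\beta$ and the terms $O(\cdot),o(\cdot)$ may depend on $\beta$. Sites are
identified with unit cubes, and distances are in $\ell^\infty$. Paths and components of
sites are $*$-connected, meaning that consecutive cubes share a vertex. We write
$\theta_v\sigma$ for $\sigma$ seen from $v$, and $\theta_x=\theta_{(x,0)}$. We fix
\[
\kappa=\tfrac1{100},\qquad r=\lceil\log^{10}n\rceil .
\]

We use the FKG, Griffiths and GHS inequalities freely. We also use the four functions
theorem \cite{AD78} in the following form. If $\nu=F\mu_R^j$ with $F\geq0$ increasing,
and $\nu'=\mu_R^{j'}$ with $j'\le j$, then for all events $A,B$,
\begin{equation}\label{eq:AD}
\nu(A)\,\nu'(B)\le\nu(A\vee B)\,\nu'(A\wedge B),
\end{equation}
where $A\vee B=\{\sigma\vee\sigma':\sigma\in A,\ \sigma'\in B\}$. This extends to
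infinite volume by approximating $A$ and $B$ with compact sets. Here and below,
$R=\Z^2$ is allowed.

\subsection{Contours and walls}
A \emph{contour} is a component, under sharing a vertex, of the set of faces that
separate opposite spins. With plus boundary conditions, contours form a polymer model
with activities $q^{|\gamma|}$. Its cluster expansion \cite[Ch.~5]{FV17} reads
\begin{equation}\label{eq:ce}
\log Z^+_\Lambda=\sum_{X\text{ in }\Lambda}\Phi(X),\qquad \Phi(X)=\phi(X)\,q^{|X|}.
\end{equation}
Here a \emph{cluster} $X$ is a connected finite multiset of contours, $|X|$ is its
number of faces, and $\phi$ is the Ursell coefficient. The sum of $|\phi(X)|$ over the
clusters with $|X|=k$ that touch or enclose a given site is at most $C^k$.

Under $\mu_R^j$ one contour, the interface $I$, is attached to the boundary, and the
others are \emph{bubbles}. We recall Dobrushin's description of $I$; see \cite{Dob72}
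and \cite[\S2]{GL22}. A ceiling face is a horizontal face of $I$ that is alone in its
column. The \emph{walls} are the components of the remaining faces, and distinct walls
have disjoint projections. A wall \emph{nests} the points of the plane that its
projection contains or surrounds. The interface is determined by its walls, recorded up
to vertical translation, and any subfamily of these walls again defines an interface.
The faces over a point, and the position of a wall, depend only on the walls that nest
them.

An \emph{object} is a wall or a bubble. The size $|O|$ of a bubble is its number of
faces. The size of a wall is its excess area, which is at least its number of vertical
faces and at least half its number of faces. At most $C^k$ families of objects of total
size $k$ nest or enclose a given site. For distinct objects,
\begin{equation}\label{eq:peierls}
\mu_R^j(O_1,\ldots,O_k\text{ all occur})\le\prod_{i}(Cq)^{|O_i|}.
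\end{equation}
For bubbles, given $I$, this is the Peierls bound. For walls it is Dobrushin's bound on
groups of walls, summed over the at most $C^t$ ways to complete the given walls to
groups of total size $t$.

\begin{lemma}\label{lem:path}
Let $\sigma\sim\mu_R^j$ and $\sigma'\sim\mu_{R'}^j$ be independent, and let $t\ge1$.
With probability at least $1-q^{ct}$, a given site $v$ starts no path of diameter at
least $t-1$ on which, at each site, $\sigma$ or $\sigma'$ differs from $\omega^j$. The
same holds for plus boundary conditions.
\end{lemma}

\begin{proof}
Each site of such a path is enclosed by a bubble, or has its column nested by a wall,
in one of the two configurations. Assign to it that bubble or the outermost such wall.
Passing to last visits, extract sites $v=v_1,v_1',v_2,v_2',\ldots$, where $v_{i+1}$ is
adjacent to $v_i'$, the sites $v_i,v_i'$ are assigned the same object, and different
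$i$ have different objects. Let the $i$th link be that bubble, or the family of all
walls nesting the column of $v_i$ or $v_i'$. The links are disjoint. A link of size $k$
has $|v_i-v_i'|\le Ck$, and given $v_i$ there are at most $C^k$ choices for the link and
for $v_{i+1}$. The total size is at least $ct$, so the claim follows by summing
\eqref{eq:peierls}.
\end{proof}

Exchanging $\sigma$ and $\sigma'$ on a finite component of $\{\sigma\ne\sigma'\}$ that
avoids the boundaries preserves the law of the pair. By Lemma~\ref{lem:path},
covariances and the influence of the boundary under $\mu_R^j$ and $\mu_R^+$ therefore
decay exponentially. In particular they are at most $e^{-r}$ at distance $r$, for
functions bounded by $1$ that depend on a cube of side $O(r)$.

\subsection{The coarse height}
All sites considered below lie in the window $\mathbb W=[-n\log n,n\log n]^3$. An
object is \emph{big} if its size is at least $\log^2n$ and it nests or encloses a site
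of $2\mathbb W$. Let $M=M(\sigma)$ be the total size of the big objects. By
\eqref{eq:peierls} and an exponential moment bound, $M=0$ with high probability, and
\begin{equation}\label{eq:M}
\mu_R^j(M\ge t)\le 2(Cq)^t .
\end{equation}
For a wall $W$, let $u_W(x)$ be the signed number of sites in column $x$ between the
flat interface and the interface whose only wall is $W$. The \emph{coarse height} of
$\sigma\sim\mu_R^j$ is $u=u_\sigma:=j+\sum_{W\text{ big}}u_W$. By the Sobolev
inequality,
\begin{equation}\label{eq:sob}
\sum_{x\sim y}|u(x)-u(y)|\le M,\qquad \sum_x(u(x)-j)^2\le CM^2 .
\end{equation}

Consider a pair $(\sigma,\sigma')$, possibly with different $R$ and $j$. A column is
\emph{regular} if no big object of either configuration projects within distance $5r$
of it. Near such a column both coarse heights are constant. A site $(x,z)$ is
\emph{wrong} for $\sigma$ if its spin differs from that of $\omega^{u_\sigma(x)}$. For
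$v$ in a regular column, let $Y_v$ be the largest $t\le r$ such that $v$ starts a path
of diameter at least $t-1$ whose sites are each wrong for $\sigma$ or $\sigma'$, with
$Y_v=0$ if there is none. In the other columns, set $Y_v=r$.

\begin{definition}
The pair is \emph{typical} if $M(\sigma),M(\sigma')\le n^{1+\kappa}$ and
\begin{equation}\label{eq:typ}
\#\{x\in U:Y_{(x,z)}\ge t\}\le\tfrac14e^{-t}|U|+n^{1+3\kappa}
\end{equation}
for all $z$, all $1\le t\le r$, and all sets $U$ of columns with at most $n^{1+2\kappa}$
boundary edges. A configuration $\sigma$ is typical if $(\sigma,\sigma)$ is.
\end{definition}

\begin{lemma}\label{lem:typ}
Two independent samples form a typical pair except with probability
$\exp(-2n^{1+\kappa})$.
\end{lemma}

\begin{proof}
By \eqref{eq:M} we may assume the bounds on $M$, and then at most $Cr^2n^{1+\kappa}$
columns are irregular. Near a regular column, the proof of Lemma~\ref{lem:path} uses
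only objects that are not big and lie within distance $3r$. Hence $k$ given columns at
mutual distance more than $10r$ are all regular, with $Y\ge t$ in layer $z$, with
probability at most $p^k$, where $p=e^{-t}/8$. Split $U$ into $Cr^2$ classes of such
columns. In a class $U'$, the number $N$ of these events has
$\bE2^N\le e^{p|U'|}$, so it exceeds $2p|U'|+a$ with probability at most $2^{-a}$. Take
$a=cn^{1+3\kappa}/r^2$, and sum over the $\exp(Cn^{1+2\kappa}\log n)$ choices of
$U,z,t$.
\end{proof}

In the next statements the boundary levels $j$ and the integer $h$ lie in $[-r,r]$. The
first one says that coarse heights respect the lattice operations.

\begin{lemma}\label{lem:compare}
Let $\sigma,\sigma',\sigma''$ be typical, with coarse heights $u,u',u''$, and let $U$
have at most $n^{1+\kappa}$ boundary edges. If $\sigma''\le\sigma\vee\sigma'$ over $U$
in the layers $|z|\le\sqrt n$, then
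\[
\sum_{x\in U}(u''-u\vee u')_+\le Cn^{2-\kappa}.
\]
If the hypothesis holds only in the layers above $h$, the bound holds with
$u\vee u'\vee h$ in place of $u\vee u'$. The symmetric statements hold for
$\sigma''\ge\sigma\wedge\sigma'$.
\end{lemma}

\begin{proof}
Let $U_z=\{x\in U:u''(x)\ge z>u(x)\vee u'(x)\}$. By \eqref{eq:sob}, this set has at
most $n^{1+2\kappa}$ boundary edges. For $x\in U_z$ the site $(x,z)$ is wrong for one of
the three configurations, so \eqref{eq:typ} gives
$|U_z|\le\frac34|U_z|+3n^{1+3\kappa}$. Sum this over $|z|\le n^{3\kappa}$. By
\eqref{eq:sob}, the other layers contribute at most $Cn^{2+2\kappa}/n^{3\kappa}$.
\end{proof}

\begin{lemma}\label{lem:loceq}
Let $\sigma\sim\mu_R^{j_0}$, where $R$ has side at most $4n$. Let $|g|\le1$ depend on
the spins in $[-r,r]^3$, and let $|\varphi_x|\le1$. Except with probability
$\exp(-n^{1+\kappa})$,
\[
\Big|\sum_{x\in R}\varphi_x\big(g(\theta_x\sigma)-\mu^{u_\sigma(x)}(g)\big)\Big|
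\le n^{2-\kappa}.
\]
\end{lemma}

\begin{proof}
Fix $|j|\le n^{3\kappa}$ and an independent $\sigma'\sim\mu^j$. For a deterministic
$U\subset R$, let $U^\circ$ consist of those $x\in U$, at distance more than $3r$ from
$R^c$, for which every component of $\{\sigma\ne\sigma'\}$ meeting $x+[-r,r]^3$ has
diameter less than $r$. Exchange $\sigma$ and $\sigma'$ on these components according
to independent fair coins. The sum
$\sum_{U^\circ}\varphi_x(g(\theta_x\sigma)-g(\theta_x\sigma'))$ is an odd function of
at most $Cn^2r$ coins, each of which changes it by at most $Cr^2$. By the bounded
differences inequality, its absolute value exceeds $n^{1.7}$ with probability at most
$\exp(-n^{1.3})$. A union bound covers all $U$ with at most $n^{1+2\kappa}$ boundary
edges, and hence $U_j:=\{x\in R:u_\sigma(x)=j\}$ when $\sigma$ is typical.

Given $\sigma$, with probability at least $\frac12$ we have both $M(\sigma')=0$ and, by
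Chebyshev's inequality,
$|\sum_{U_j}\varphi_x(g(\theta_x\sigma')-\mu^j(g))|\le n^{1.1}$. If moreover the pair
is typical, \eqref{eq:typ} at $t=r$ gives $|U_j\setminus U_j^\circ|\le n^{1.1}$. So the
columns of $U_j$ contribute at most $2n^{1.7}$, except with probability
$3\exp(-2n^{1+\kappa})$. Sum over $j$, and note that by \eqref{eq:sob} at most
$Cn^{2-4\kappa}$ columns remain.
\end{proof}

\subsection{Exchanging clusters}
Let $\sigma,\sigma'$ be independent, each satisfying the Ising Gibbs equations in a
finite set $B$, and put $\cD=\{\sigma<\sigma'\}$. A site of $\cD$ is \emph{large} if
its component in $\cD$ has diameter at least $r$. Let $N_B$ be the number of edges from
$B$ to $B^c$ whose endpoints are both large.

Open independently, with probability $1-q^2$, each edge whose endpoints both lie in
$\{\sigma<\sigma'\}$ or both lie in $\{\sigma>\sigma'\}$. Let
$(\tilde\sigma,\tilde\sigma')$ be obtained by exchanging $\sigma$ and $\sigma'$ on every
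open cluster contained in $B$.

\begin{lemma}\label{lem:swap}
The pair $(\tilde\sigma,\tilde\sigma')$ has the law of $(\sigma,\sigma')$. Given
$(\sigma,\sigma')$, with probability at least $q^{2N_B}$ we have
\begin{equation}\label{eq:swap}
\sigma'\le\tilde\sigma\le\sigma\vee\sigma',\qquad
\sigma\wedge\sigma'\le\tilde\sigma'\le\sigma
\end{equation}
at all sites of $B$ at distance more than $r$ from $\cD\setminus B$.
\end{lemma}

\begin{proof}
Given $\{\sigma\ne\sigma'\}$, the values of $\sigma$ on this set form an Ising model in
which an unsatisfied edge has weight $q^2$, with zero field in $B$. The open edges are
its Edwards--Sokal bonds, so flipping the clusters contained in $B$ preserves the law.
If the $N_B$ edges are closed, then the open cluster of any site of $\cD$ as in the
statement lies in $B$, and so it is exchanged. Off $\cD$, \eqref{eq:swap} always holds.
\end{proof}

It remains to find sets $B$ for which $N_B$ is small. We state the bound for a more
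general set $\cD$, with large sites defined as before. The set $\Delta$ is empty in all
applications but one.

\begin{lemma}\label{lem:few}
Let $(\sigma,\sigma')$ be typical, with coarse heights $u,u'$, and let
$\Delta\subset\Z^3$. Suppose that each site $(x,z)$ of $\cD$ is wrong, or has
$u(x)<z\le u'(x)$, or lies in $\Delta$. Suppose also that $\sigma'=+$ on
$\cD\cap\{z>r\}$ and $\sigma=-$ on $\cD\cap\{z<-r\}$. Then only $o(n^2)$ large sites
have $|z|>n^{3\kappa}$. Moreover, if $L\ge1$ and $U$ has at most $n^{1+2\kappa}$
boundary edges, then the number of large sites over $U$ is at most
\[
Ce^{-L}|U|+C\sum_{x\in U:\,u'>u}\big(L+|u-h|+|u'-h|\big)
+C\sum_{(x,z)\in\Delta:\,d(x,U)\le r}\big(L+|z-h|\big)^3+o(n^2).
\]
\end{lemma}

\begin{proof}
A large site with $z>n^{3\kappa}$ lies on a plus path of $\sigma'$ of diameter $r$. So
it is enclosed by a big bubble, and there are at most $CM^{3/2}$ such sites, or it is
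on the plus side of the interface. To count the latter, let $f(x)$ be the number of
sites in column $x$ between the flat interface and the one built from the big walls.
As in \eqref{eq:sob}, $\|f\|_2\le CM$. The other walls move the faces of a column by at
most $2\log^4n$. Hence column $x$ contributes at most $f(x)$, and contributes nothing
unless $f(x)\ge n^{3\kappa}/2$ or it lies in the projection of a big wall. The total is
at most $2n^{-3\kappa}\|f\|_2^2+CM^{1/2}\|f\|_2=o(n^2)$. The case $z<-n^{3\kappa}$ is
symmetric.

For $|z|\le n^{3\kappa}$, put $t(z)=\lceil L+|z-h|/2\rceil\wedge r$. By \eqref{eq:typ},
at most $Ce^{-L}|U|+o(n^2)$ sites over $U$ have $Y\ge t(z)$. Any other large site
$(x,z)$ is in a regular column, within distance $t(z)$ of a site $(x',z')\in\cD$ that is
not wrong. If $u(x')<z'\le u'(x')$, then $u'(x)>u(x)$ and
$|z-h|\le C(L+|u(x)-h|+|u'(x)-h|)$. Otherwise $(x',z')\in\Delta$, and the two sites are
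within distance $C(L+|z'-h|)$.
\end{proof}

We apply the lemma to a collar $U$ of width $\eta n$ around a polygon. Consider the
prisms $B$ whose sides lie in the collar and whose top and bottom are at heights
$\pm t$, with $t\in[n/4,n/2)$. By averaging, if there are at most $\epsilon n^2$ large
sites over $U$, then one of $O(n^2)$ such prisms has
\begin{equation}\label{eq:section}
N_B\le C\epsilon n/\eta+o(n).
\end{equation}
Fixing this prism costs only a polynomial factor in probability.

\section{Change of measure: from the floor to an area tilt}\label{sec:tilt}

\subsection{Long clusters}
Index the layers by their depth, increasing downwards. A layer is a \emph{cut} of a
cluster $X$ if $X$ has exactly four vertical faces in it, counted with multiplicity.
These faces belong to one contour and surround one site. Capping the contour below,
respectively above, that site splits $X$ into an upper cluster $X'$ and a lower cluster
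$X''$. Conversely, two clusters that end and begin with the same cut can be glued. The
contour through the cut is a cut vertex of the incompatibility graph, so the Ursell
coefficient factorizes and
\begin{equation}\label{eq:factor}
\Phi(X)=q^{-6}\,\Phi(X')\,\Phi(X'').
\end{equation}
Let $X^\uparrow$ be the upper cluster at the first cut of depth at least $0$, with
$X^\uparrow=X$ if there is no such cut. The number $m$ in the next lemma is identified
with \eqref{eq:m} in Lemma~\ref{lem:chi}.

\begin{lemma}\label{lem:renewal}
There is $m$, with $e^{-m}=q^4(1-q^2+O(q^4))$ as $q\to0$, for which the following
holds. Let $\cS$ be a finite set of sites at depth $0$. Let $|f|\le1$ be a function on
clusters that vanishes unless the cluster encloses a site of $\cS$. Then
\[
a(k):=\sum_{X\text{ reaching depth }k}f(X^\uparrow)\Phi(X)
\quad\text{satisfies}\quad
|a(k+1)-e^{-m}a(k)|\le C_\beta|\cS|\,q^{5k}\qquad(k\ge0).
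\]
\end{lemma}

\begin{proof}
Let $p_k=q^{-6}\sum\Phi(X)$, summed over the clusters whose top layer is a cut through
a fixed site, whose bottom layer is a cut $k$ layers lower, and which have no other
cut. For $k=1$, the domino contributes $q^4$, the eight contours formed by two
diagonally touching cubes contribute $q^6$ each, and the nine pairs of touching unit
contours contribute $-q^6$ each. So $p_1=q^4-q^6$. For $k\ge2$ we have $|X|\ge6k+6$,
whence $|p_k|\le(Cq)^{6k}$. Put $p(s)=\sum_kp_ks^k$. By Rouch\'e's theorem, $1-p(s)$ has
exactly one zero in $|s|\le q^{-5}$. It is real, we call it $e^m$, and it has the stated
expansion.

Split each cluster at all of its cuts of nonnegative depth. By \eqref{eq:factor},
\[
\sum_{k\ge0}\big(a(k)-a(k+1)\big)s^k=A_0(s)+\frac{A_1(s)A_2(s)}{1-p(s)},
\]
where $A_0$ accounts for the clusters with no such cut, $A_1$ for the part above the
first cut, and $A_2$ for the part below the last. A layer that is crossed and is not a
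cut has at least six vertical faces. Hence the $k$th coefficients of $A_0$ and $A_1$ are
at most $C|\cS|(Cq)^{6k}$, and that of $A_2$ is at most $C_\beta(Cq)^{6k}$. After
multiplication by $1-e^{-m}s$, the series is analytic and bounded by $C_\beta|\cS|$ on
$|s|\le q^{-5}$. Apply Cauchy's estimate and sum over $k$.
\end{proof}

We shall use the elementary fact that, for fixed $\delta\in(0,1]$ and $\beta$ large,
\begin{equation}\label{eq:elem}
a(k+1)-e^{-m}a(k)=O(q^{(4+\delta)k})\quad\Longrightarrow\quad
a(k)=a_\infty e^{-mk}+O(q^{(4+\delta)k})
\end{equation}
for some constant $a_\infty$. Let $\mathsf m_k$ be the magnetization at a site in the
top layer of a horizontal slab of $k$ layers with plus boundary conditions, and set
$\mathsf m_0=1$.

\begin{lemma}\label{lem:chi}
We have $\mathsf m_{k-1}-\mathsf m_k\ge c_\beta e^{-mk}$ for all $k\ge1$. Moreover, $m$
is given by \eqref{eq:m}.
\end{lemma}

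\begin{proof}
By \eqref{eq:ce}, $\log\mathsf m_k=-2\sum\Phi(X)$, summed over the clusters in the slab
in which an odd number of contours enclose the site. Lemma~\ref{lem:renewal} and
\eqref{eq:elem} give $\mathsf m_k-\mathsf m_\infty=a_\infty e^{-mk}+O(q^{5k})$. By FKG,
$\mathsf m_{k-1}-\mathsf m_k$ is at least half the covariance of the two ends of a
column of the slab. By GHS, this covariance decreases if all other spins are frozen to
plus. The column is then a Markov chain. The odds of a minus are some $o\in[q^4,q^2]$
after a minus, and $q^2o$ after a plus, so the covariance is at least
$c_\beta(q^4/2)^k$. This forces $a_\infty>0$ and proves the first claim.

In the same way, conditioning $\mu^+$ to be plus on a layer at distance $k$ raises the
magnetization by $(a'_\infty+o(1))e^{-mk}$, with $a_\infty'>0$. Write
$G(v)=\Cov_{\mu^+}(\sigma_0,\sigma_v)$. The increase is at least $G(ke_3)/2$.
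Conditioning one site at a time and using GHS, it is at most the sum of $G(v)$ over that
layer. By \cite{MMS77}, $G(v)\le G(|v|e_3)$ and $G(\ell e_3)$ is decreasing in $\ell$.
Thus $G(ke_3)\le C_\beta e^{-mk}$ and
$c_\beta e^{-mk}\le Ck^2G(ke_3)+C_\beta\sum_{\ell>2k}\ell e^{-m\ell}$, which gives
\eqref{eq:m}.
\end{proof}

\subsection{A correlation inequality}
The next lemma bounds a deficit of magnetization by the cost of a floor.

\begin{lemma}\label{lem:influence}
Let $S\subset\Gamma\subset\Lambda$ be finite, let $\eta$ be any boundary condition, and
let $\cF$ be the event that $\sigma\equiv+$ on $S$. Put
$\delta(w)=\mu^+_\Lambda(\sigma_w\mid\cF)-\mu_\Lambda^\eta(\sigma_w\mid\cF)$. Then
\[
\log\frac{\mu_\Lambda^+(\cF)}{\mu_\Lambda^\eta(\cF)}\ge\frac\beta4
\sum_{v\in\Gamma,\ w\in\Lambda\setminus\Gamma,\ v\sim w}
\delta(w)\big[\mu_\Gamma^+(\sigma_v\mid\cF)-\mu_\Gamma^+(\sigma_v)\big].
\]
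\end{lemma}

\begin{proof}
Write $\langle\cdot\rangle_g$ for the Ising model on a finite set with free boundary
and external fields $g$. We first show that if $k\ge0$ and $|g|\le g'$, then
\begin{equation}\label{eq:dup}
\langle\sigma_x\rangle_{g+k}-\langle\sigma_x\rangle_{g-k}\ge
\langle\sigma_x\rangle_{g'+k}-\langle\sigma_x\rangle_{g'-k}.
\end{equation}
For independent samples with fields $g\pm k$, the disagreement set $D$ has weight
$Z_D(k)Z_{D^c}(g)$. Here $Z_A(g)$ is the partition function on $A$ with the couplings
and the fields $g$ doubled. The left side of \eqref{eq:dup} is the mean of
$2\cdot\one_{x\in D}\langle\sigma_x\rangle_{D,k}$, an increasing function of $D$. Now
\[
\frac{Z_{A\cup\{v\}}(g)}{Z_A(g)}=
\Big\langle2\cosh\Big(2g_v+\beta\sum_{w\in A,\,w\sim v}\sigma_w\Big)\Big\rangle_{A,g}.
\]
By the Griffiths inequalities, this increases with $A$ when $g\ge0$, and it increases
when $g$ is replaced by $g'$. So the law of $D$ for $g'$ satisfies the FKG lattice
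condition, and the law for $g$ has an increasing density with respect to it. This proves
\eqref{eq:dup}.

Add a field $t\ge0$ on $S$, and let $\delta_t(w)$ be the difference of the
magnetizations under the plus and $\eta$ boundary conditions. The left side of the lemma
equals $\int_0^\infty\sum_{x\in S}\delta_t(x)\,dt$, and \eqref{eq:dup} gives
$\delta_t(w)\ge\delta(w)$. Couple the two measures monotonically off $\Gamma$, so that
they disagree at $w$ with probability $\delta_t(w)/2$. They induce fields $g\pm k$ on
$\Gamma$, where $k_v$ is $\beta/2$ times the number of disagreeing neighbors of $v$. We
have $|g|\le g'$, where $g'+k$ is the field induced by the plus boundary condition on
$\Gamma$. By \eqref{eq:dup} and GHS, the conditional difference of the magnetizations at
$x$ is at least
\[
\langle\sigma_x\rangle_{g'+k}-\langle\sigma_x\rangle_{g'}
\ge\sum_vk_v\Cov_{g'+k}(\sigma_x,\sigma_v).
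\]
Finally, $\sum_{x\in S}\Cov_{g'+k}(\sigma_x,\sigma_v)$ is the $t$-derivative of
$\langle\sigma_v\rangle_{g'+k}$. Take expectations and integrate over $t$.
\end{proof}

\subsection{The area tilt}
From now on, $\cF$ is the event that layer $0$ is plus. Set
\[
H_0=\lfloor m^{-1}\log n\rfloor,\qquad z_1=\lfloor(1-\kappa/10)H_0\rfloor,\qquad
\bar\psi=n^{-1+\kappa/5},
\]
and call layer $z_1$ the \emph{screen}. For $j\ge z_1$, the conditional probability of
$\cF$ under $\mu_R^j$, given the spins on and above the screen, is an increasing function
$F$ of the screen. It does not depend on $j$, and is the same under $\mu_R^+$. The screen
is \emph{good} if each connected set $S$ of its sites contains at most $|S|/4+C_1H_0$
minus spins, where $C_1$ is a large absolute constant. This is an increasing event.

\begin{lemma}\label{lem:screen}
There is a function $0\le\psi\le\bar\psi$ of the screen spins within distance $r$ of
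$(0,z_1)$ such that, for every square $R$ of side $b\le4n$:
\begin{enumerate}[(a)]
\item under $\mu_R^+$, and under $\mu_R^j$ for $j\ge H_0-\sqrt{H_0}$, the screen is good
with probability $1-O(n^{-10})$;
\item if the screen is good, then
$\log\big(F(\sigma)/F(+)\big)=-\sum_{y\in R}\psi(\theta_y\sigma)+O(br\bar\psi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $D=500/\kappa$. Say that a screen site is covered by any bubble that encloses
it, and by any wall that projects within distance $D$ of its column. A minus site that is
not covered lies above a flat square of the interface, of side $D$, at depth at least
$\kappa H_0/20$. The walls nesting it then have total size at least $100H_0$. By
\eqref{eq:peierls}, this occurs somewhere with probability $O(n^{-10})$. An object $O$
covers at most $CD^2|O|$ sites. If $\Sigma$ is the total size of the objects that cover
a site of $S$, then \eqref{eq:peierls} gives $\bE e^{\beta\Sigma/2}\le e^{|S|}$. Apply
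Markov's inequality and sum over the at most $b^2C^k$ connected sets of size $k$.

(b) Let $\mu^s$ be the law below a good screen $s$. Draw the contours as if the screen
were plus. They form a polymer model with activities $q^{|\gamma|-2a(\gamma)}$, where
$a(\gamma)$ counts the faces of $\gamma$ adjacent to minus spins of $s$. Let $\gamma$
have $k$ horizontal and $k'$ vertical faces. Its interior projects onto a connected set
of at most $k/2$ columns, so $k-2a(\gamma)\ge\max\{0,\frac34k-2C_1H_0\}$. Its activity is
thus at most $q^{k'}e^{-C_2(3k/4-2C_1H_0)}$ for any $C_2\le\beta$. Take for $C_2$ a large
absolute constant. The Peierls argument then gives, for the site $y'$ under a screen
site $y$,
\begin{equation}\label{eq:below}
\begin{split}
\mu^s(\text{a minus path joins $y'$ to layer }0)&\le e^{CH_0}(Cq)^{4z_1}=o(\bar\psi),\\
\mu^s(\text{$y'$ starts a minus path of diameter }r)&\le e^{CH_0-r}.
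\end{split}
\end{equation}
Conditioning a set to be plus raises the probability that $\sigma_{y'}=+$ by at most the
probability of a minus path from $y'$ to that set. This follows by revealing the minus
components that meet the set.

Change the minus spins of $s$ to plus one at a time, in lexicographic order. All the
intermediate screens are good. If $s'$ is the screen just after $y$ is changed, then
this step increases $\log F$ by
\[
\log\frac{\mu^{s'}(e^{-\beta\sigma_{y'}})}{\mu^{s'}(e^{-\beta\sigma_{y'}}\mid\cF)},
\]
which lies in $[0,\bar\psi]$ by \eqref{eq:below}. Define $\psi(\theta_y\sigma)$ by the
same expression, with all spins at distance more than $r$ from $y$ frozen to plus. Set
it to $0$ if $s_y=+$ or if this modified $s'$ is not good. By \eqref{eq:below}, the two
quantities differ by $O(e^{-r/2})$, unless $y$ is one of the $O(br)$ sites near the
boundary of $R$.
\end{proof}

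\begin{proposition}\label{prop:tilt}
There is $\fa_0>0$ such that, for every fixed $K$ and uniformly in $j\ge H_0-K$,
\[
n\big(\mu^j(\psi)-\mu^+(\psi)\big)=\fa_0\,n\,e^{-mj}+o(1).
\]
\end{proposition}

\begin{proof}
For a square $R$ of side $b$, let $\varrho_j(b)=1-\mu_R^j(\cF)/\mu_R^+(\cF)$. This is
nonnegative and decreasing in $j$. By Lemma~\ref{lem:screen}, a good screen has
$F/F(+)=1-\sum_y\psi(\theta_y\sigma)+O(br\bar\psi+b^4\bar\psi^2)$, and always
$F\le F(+)$. Taking expectations,
\begin{equation}\label{eq:smallbox}
b^{-2}\varrho_j(b)=\mu^j(\psi)-\mu^+(\psi)+O(n^{-1.02})
\qquad(n^{1/45}\le b\le n^{1/35},\ j\ge H_0-K).
\end{equation}
Let $b_j=\lfloor q^{-j/10}\rfloor$ and $V(j)=b_j^{-2}\varrho_j(b_j)$. We show below that
\begin{equation}\label{eq:rec}
|\varrho_{j+1}(b)-e^{-m}\varrho_j(b)|\le C_\beta\,b^2q^{4.05j}\qquad\text{for }b=b_j.
\end{equation}
With $n=\lceil e^{mj}\rceil$, \eqref{eq:smallbox} applies to both $b_j$ and $b_{j+1}$.
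Hence $V(j+1)-e^{-m}V(j)=O(q^{4.05j})$, and by \eqref{eq:elem},
$V(j)=(\fa_0+o(1))e^{-mj}$ for some $\fa_0$. Together with \eqref{eq:smallbox}, this
gives the claim for bounded $j-H_0$. Monotonicity in $j$ makes it uniform.

To see that $\fa_0>0$, apply Lemma~\ref{lem:influence} in the cylinder, with $\Gamma$
the layers up to $j$. Above the screen, conditioning on $\cF$ multiplies probabilities
by at most $1+o(1)$, so $\delta(w)\ge1$ in layer $j+1$. Away from the sides, the bracket
in that lemma is $\mathsf m_j-\mathsf m_\infty+O(e^{-r})\ge c_\beta e^{-mj}$. Thus
$V(j)\ge c_\beta e^{-mj}$.

It remains to prove \eqref{eq:rec}. Fix the boundary level and move the floor instead.
Let depth $1$ be the first layer under the flat interface, so that in $\varrho_i$ the
floor is at depth $i+1$. For $I$ not reaching that depth, let
$\pi_i(I)=q^{|I|}\exp(-\sum\Phi(X))$, where the sum is over the clusters in the cylinder
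that touch $I$ and do not reach depth $i+1$. Let $\zeta_i=\sum_I\pi_i(I)$. By
\eqref{eq:ce}, $\varrho_i=1-\zeta_i/\zeta_\infty$, and $\pi_i/\zeta_i$ is the law of $I$
given the floor. Write $\mu$ for the measure with no floor, and take $i\in\{j,j+1\}$.

\smallskip\noindent\textbf{I. The first cut.}
Let $T\ge1$ be the least depth at which $I$ has at most four vertical faces, hence zero
or four. We claim that
\begin{equation}\label{eq:T}
\mu(T>t)\le Cb^4(Cq)^{6t}.
\end{equation}
If $T>t$, pick a vertical face at depth $t$, and let $I_1$ be the interface formed by
the walls nesting it. If $I_1$ has a cut at some depth up to $t$, let $t'$ be the last
one. Pick a vertical face of $I$ at depth $t'$ that is not in $I_1$, and add the walls
nesting it. The new interface has no cut above depth $t'$. Indeed, two walls are present
at depth $t'$, whereas all vertical faces under a cut belong to one wall, their
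projections being connected through columns with several horizontal faces. In either
case, the walls nesting two points have at least six vertical faces at each depth up to
$t$, and \eqref{eq:T} follows from \eqref{eq:peierls}.

The event $\{T>t\}$ says that the minus component of the upper boundary has at least two
sites at each depth up to $t$, so it is decreasing. By FKG and $\zeta_i\le\zeta_\infty$,
the interfaces with $T>3j/4$ contribute at most $C_\beta b^4(Cq)^{4.5j}\zeta_\infty$ to
each of $\zeta_i$ and $\zeta_\infty$.

\smallskip\noindent\textbf{II. Summing below the cut.}
For $T=t\le3j/4$, let the \emph{base} $I_0$ be $I$ itself if it has no vertical face at
depth $t$. Otherwise, obtain $I_0$ by capping $I$ under its cut site $v$ at depth $t$.
The base is again an interface with $T=t$. The total $\pi_i$-weight of the interfaces
with base $I_0$ is $\pi_\infty(I_0)e^{\Sigma_i}G_i$. Here $\Sigma_i$ is the sum of $\Phi$
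over the clusters in the cylinder that touch $I_0$ and reach depth $i+1$. In the first
case $G_i=1$. In the second,
\[
G_i=\sum_\gamma q^{|\gamma|-6}\exp\Big(-\sum_{X\text{ touching $\gamma$ but not }I_0}
\Phi(X)\Big),
\]
where $\gamma$ ranges over the contours whose top layer is the single site $v$, and both
$\gamma$ and $X$ lie in the cylinder above the floor. Each term is a derivative of
\eqref{eq:ce} in the activity of $\gamma$. Hence $q^6G_i$ is the sum of $\Phi$ over the
clusters in which exactly one contour touches $I_0$, this contour being such a $\gamma$.

We have $|G_\infty|\le C$ and
$|\Sigma_i|+|G_\infty-G_i|\le C_\beta b^2(Cq)^{4(j-t)}=o(1)$. Therefore
\[
G_\infty-e^{\Sigma_i}G_i=(G_\infty-G_i)-G_\infty\Sigma_i+O\big(b^4(Cq)^{8(j-t)}\big).
\]
The conditions on the clusters in $\Sigma_i$ and in $G_\infty-G_i$ are unchanged by
truncation at a cut of depth at least $t+1$, except for the condition of staying in the
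cylinder. So both sums are, up to a factor $q^{-6}$ and a boundary error, of the form
$a(i-t)$ in Lemma~\ref{lem:renewal}, with $|\cS|=b^2$.

The boundary error comes from clusters that touch a face $f$ of $I_0$, reach the floor
and leave the cylinder. If $f$ is at depth $d$ and at distance $\ell$ from the sides,
these clusters contribute at most $C_\beta(Cq)^{4(j-d)}e^{-\ell}$. By
\eqref{eq:peierls}, a given face at depth $d\geq 0$ belongs to $I$ with probability at
most $C_\beta(Cq)^{4d}$. So the error, summed over the bases with weights $\mu(I_0)$, is
at most $C_\beta b(Cq)^{4j}$.

Collecting these bounds and using \eqref{eq:T}, the left side of \eqref{eq:rec} is at
most
\[
C_\beta C^j\Big[b^4q^{4.5j}+bq^{4j}
+\sum_{t\le3j/4}b^4q^{6t}\big(b^2q^{5(j-t)}+b^4q^{8(j-t)}\big)\Big]
\le C_\beta C^j\,b^2q^{4.1j},
\]
which proves \eqref{eq:rec}.
\end{proof}

\section{Monolayers and the step tension}\label{sec:ldp}

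Let $R_n=\llb-n,2n\rrb^2$. The \emph{profile} of $\sigma$ is the function
$x\mapsto u_\sigma(\lfloor nx\rfloor)$, viewed in $L^1_{\rm loc}(\R^2)$. By
\eqref{eq:M} and \eqref{eq:sob}, its laws under $\mu^0$ and $\mu_{R_n}^0$ are
exponentially tight at speed $n$. So every subsequence has a further one along which
both satisfy a large deviation principle with a good rate function
\cite[Lemma~4.1.23]{DZ98}.

\begin{proposition}\label{prop:ldp}
There is a norm $\tau$, with the symmetries of the square, such that any of these rate
functions $J$ satisfies
\[
J(\sv)\ge\sum_{i\ge1}P_\tau(\{\sv\ge i\})
\]
for all $\sv:\R^2\to\Z_+$ supported in $Q$. Equality holds if $\sv$ is an indicator, or
if it is bounded with convex level sets. Moreover,
\begin{equation}\label{eq:tau}
\tau(e_1)\ge\beta-\tfrac1{10},\qquad\tau(e_1+e_2)\le2\beta-\tfrac13.
\end{equation}
\end{proposition}

\begin{proof}
If $\sv$ equals $j$ outside a compact set, we write $J(\sv)$ for $J(\sv-j)$, its rate
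under the boundary level $j$. We put $J(E)=J(\one_E)$. Events $A_n$ of typical
configurations \emph{realize} $\sv$ if their profiles tend to $\sv$ uniformly and their
probabilities are $e^{-nJ(\sv)+o(n)}$. Such events exist whenever $J(\sv)<\infty$.
Conversely, events on which the profile tends to $\sv$ have probability at most
$e^{-nJ(\sv)+o(n)}$. By Lemma~\ref{lem:typ}, atypical configurations and pairs can be
discarded at every stage.

\smallskip\noindent\textbf{I. Submodularity and locality.}
Applying \eqref{eq:AD} and Lemma~\ref{lem:compare} to realizing events gives
\begin{equation}\label{eq:sub}
J(\sv\vee\sw)+J(\sv\wedge\sw)\le J(\sv)+J(\sw).
\end{equation}
Next let $D$ be a finite union of polygons. Suppose that $\sv\le\sw$ on $D$ and
$\sv=\sw$ near $\partial D$. If $\tilde\sv,\tilde\sw$ are obtained by exchanging
$\sv,\sw$ on $D$, then
\begin{equation}\label{eq:loc}
J(\tilde\sv)+J(\tilde\sw)\le J(\sv)+J(\sw).
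\end{equation}
Indeed, let independent $\sigma,\sigma'$ realize $\sv,\sw$. Over a collar around
$n\partial D$, the second term in Lemma~\ref{lem:few} is $o(n^2)$ for every $L$, by the
$L^1$ convergence of the profiles. So \eqref{eq:section} gives a prism with $N_B=o(n)$.
By Lemmas~\ref{lem:swap} and~\ref{lem:compare}, the exchanged pair then has profiles
tending to $\tilde\sv,\tilde\sw$ with conditional probability $e^{-o(n)}$.

The two samples may come from different volumes. Taking $\sv=0$ shows that the rate
functions for $\mu^0$ and $\mu_{R_n}^0$ agree on the nonnegative profiles supported in
$Q$. From now on we work in infinite volume. There $J$ is invariant under translations
and, by reflecting the layers and flipping the spins, under $\sv\mapsto-\sv$.

\smallskip\noindent\textbf{II. Definition of $\tau$, and the bound $J(E)\le P_\tau(E)$.}
Let $(\sigma,\sigma')$ have law $\bP=\mu^0\otimes\mu^1$. For a segment
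$\gamma\subset\R^2$ of length $\ell$, let $N(\gamma)$ be the number of sites $(x,z)$ with
$d(x,\gamma)\le4$ and $|z|\le\sqrt\ell$ whose component in $\cD$ has diameter at least
$\sqrt\ell$. For a unit vector $e$, define
\[
\tau_0(e)=\liminf_{\ell\to\infty}\,-\frac1{2\ell}\log\bE\,e^{-12\beta N([0,\ell e])}.
\]
By Jensen's inequality and Lemma~\ref{lem:path}, $\tau_0\le C\beta$. Extend $\tau_0$
homogeneously, and let $\tau$ be its convex envelope. Write $\tau_0(\gamma)$ for the
value of $\tau_0$ at the vector spanned by $\gamma$.

Let $N_n(\gamma)$ count the large sites with $|z|\le n$ and $d(x,n\gamma)\le2$. Fix
$\ell$, and let $e$ be the direction of $\gamma$. Then $N_n(\gamma)$ is at most the sum
of $N$ over $n|\gamma|/\ell+1$ lattice translates of $[0,\ell e]$, plus the number of its
sites with $|z|>\sqrt\ell$. By Lemma~\ref{lem:path}, the last number has mean at most
$Cn|\gamma|e^{-\sqrt\ell}+o(n)$. All these counts increase with $\cD$, and $\bP$ is
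positively associated for the order that raises $\sigma$ and lowers $\sigma'$. The FKG
and Jensen inequalities, with $\ell\to\infty$ along the lower limit, give
\[
\bE\,e^{-12\beta N_n(\gamma)}\ge e^{-2n\tau_0(\gamma)-o(n)}.
\]

Let $E$ be a polygon, and split $\partial E$ into $O(1/\epsilon)$ segments $\gamma_i$ of
length at most $\epsilon$. By \eqref{eq:M}, the last bound still holds on the event
$M(\sigma)+M(\sigma')\le C\epsilon n$. On that event, by \eqref{eq:sob}, the two profiles
are within $O(\epsilon^2)$ in $L^1$ of the constants $0$ and $1$. Choose $k_i$ so that
the intersection $A_i$ of this event with $\{N_n(\gamma_i)\le k_i\}$ has
$e^{-12\beta k_i}\bP(A_i)\ge e^{-2n\tau_0(\gamma_i)-o(n)}$.

Now take the join of the events $A_i$ in the above order, using the four functions
theorem and discarding atypical pairs each time. A join only shrinks $\cD$. We obtain an
event of probability at least $e^{-o(n)}\prod_i\bP(A_i)$ on which $N_n(\gamma_i)\le k_i$
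for all $i$. By Lemma~\ref{lem:compare}, the profiles on it are within $O(\epsilon)$ of
$0$ and $1$. By the first part of Lemma~\ref{lem:few}, some prism over $nE$ has
$N_B\le6\sum_ik_i+o(n)$. After the exchange, the profiles are within $O(\epsilon)$ of
$\one_E$ and $1-\one_E$. As $\epsilon\to0$, the lower semicontinuity of $J$ gives
\[
2J(E)=J(\one_E)+J(1-\one_E)\le2P_{\tau_0}(E).
\]
Replacing edges by fine zigzags, and then approximating by polygons, yields
$J(E)\le P_\tau(E)$ for every bounded $E$ of finite perimeter. On the other hand,
\eqref{eq:M} and \eqref{eq:sob} show that $J(E)$ is at least $\beta-C$ times the
perimeter of $E$. So $\tau$ is a norm.

\smallskip\noindent\textbf{III. The bound $J(E)\ge P_\tau(E)$.}
First, if a bounded set $S$ contains a neighborhood of a segment $\gamma$, then
\begin{equation}\label{eq:seg}
J(S)\ge2\tau_0(\gamma)\ge2\tau(\gamma).
\end{equation}
To see this, let $\sigma$ realize $\one_S$ and let $\sigma'$ realize the constant $1$.
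By Lemma~\ref{lem:few} there are $o(n^2)$ large sites over a neighborhood of $n\gamma$.
So some translate of $n\gamma$ that starts at a lattice point has $N=o(n)$. Hence
$\bE e^{-12\beta N}\ge e^{-nJ(S)-o(n)}$, which is \eqref{eq:seg}.

Now let $E$ be bounded with smooth boundary. Choose polygonal sets
$E_2\Subset E_1\Subset E$ whose boundaries have edges of length of order $\epsilon$ and
lie within $O(\epsilon^2)$ of $\partial E$, so that $P_\tau(E_i)=P_\tau(E)+O(\epsilon)$.
Let $S=E\setminus E_2$, a thin ribbon that contains a neighborhood of $\partial E_1$. By
\eqref{eq:sub} for $\one_E$ and $1-\one_{E_2}$, and by Part II,
\[
J(S)\le J(E)+J(E_2)\le J(E)+P_\tau(E)+O(\epsilon).
\]
Remove from $S$ a square of side $a=O(\epsilon^2)$ around each vertex of $E_1$, large
enough to sever the ribbon. This leaves a union $S'$ of pieces $S_i$ at positive distance
from each other. Let $S''$ be the part of $S'$ inside the concentric squares of side
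$3a$. Then $J(S'')\le P_\tau(S'')=O(\epsilon)$. Apply \eqref{eq:loc} to $\one_{S''}$ and
$\one_S$, with $D$ the union of the concentric squares of side $2a$. This gives
$J(S')\le J(S)+O(\epsilon)$. Next, \eqref{eq:loc} with $\sv=0$ gives
$\sum_iJ(S_i)\le J(S')$. Each $S_i$ contains a neighborhood of an edge of $E_1$,
shortened by $O(\epsilon^2)$. By \eqref{eq:seg}, we conclude that
\[
2P_\tau(E)-O(\epsilon)\le J(E)+P_\tau(E)+O(\epsilon),
\]
which is the claim for smooth $E$.

For a general bounded $E$, let $f$ be the average of the indicators of $k$ translates of
$E$. Repeated use of \eqref{eq:sub} sorts these sets into the level sets of $f$, so
$\int_0^1J(\{f>t\})\,dt\le J(E)$. By Fatou's lemma and lower semicontinuity, the same
holds for any mollification $f$ of $\one_E$. Almost all level sets of such an $f$ are
smooth. Hence $\int_0^1P_\tau(\{f>t\})\,dt\le J(E)$. The coarea formula and the lower
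semicontinuity of the total variation now give $P_\tau(E)\le J(E)$.

\smallskip\noindent\textbf{IV. Several layers.}
By \eqref{eq:sub} with $\sw=1$, we have $J(\sv)\ge J(\sv\wedge1)+J((\sv-1)_+)$.
Iterating gives the stated lower bound. Suppose that the level sets $E_i$ of $\sv$ are
convex, with $E_{i+1}\Subset E_i$. Apply \eqref{eq:loc} to $\one_{E_1}$ and $\sv\vee1$,
with $E_2\Subset D\Subset E_1$. This gives $J(\sv)\le J(E_1)+J((\sv-1)_+)$, and equality
follows by induction. General nested convex sets are limits of such families.

\smallskip\noindent\textbf{V. Proof of \eqref{eq:tau}.}
Let $E=\{|x_1|+|x_2|\le1\}$, and take $(\sigma,\sigma')\sim\bP$. The $4n$ lattice points
of $n\partial E$ are pairwise non-adjacent. Over them, by Lemma~\ref{lem:path}, the mean
number of large sites outside layer $1$ is at most $Cq^cn$. So with probability at least
$\frac13$ this number is at most $2Cq^cn$ and $M(\sigma)=M(\sigma')=0$. In the exchange,
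close all edges at these sites. At each of the $4n$ sites in layer $1$, close either the
two edges pointing inwards or the two pointing outwards. Apart from the four tips, this
has probability at least $2q^4-q^8$ per site. No open path in a large component then
crosses $n\partial E$, and we conclude as in Part II that
\[
8\tau(e_1+e_2)=2J(E)\le4\big(4\beta-\log(2-q^4)\big)+C\beta q^c .
\]
This proves the second bound.

For the first, take a finite box symmetric about layer $1$. Summing out the other layers
multiplies the planar Ising weight of the configuration $s$ in layer $1$ by a constant
times $\langle\exp(\frac\beta2\sum_xs_x(\sigma_x-\sigma_x'))\rangle$. Here $\sigma,\sigma'$
are independent copies of the upper half. This is an even function of $s$ with
nonnegative Fourier coefficients, as one sees by conditioning on $\{\sigma\ne\sigma'\}$
and applying the Griffiths inequality. So if the couplings on a set $\Gamma$ of edges of
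layer $1$ are deleted, the event that all of $\Gamma$ is unsatisfied has no more weight
than the event that all of $\Gamma$ is satisfied. Hence
$\mu^0(\text{all of $\Gamma$ is unsatisfied})\le q^{|\Gamma|}$.

Put $p=\beta-\frac1{10}$, and split each planar contour at a leftmost and a rightmost
vertex. The contours of length $k$ around a given site then have
$\sum q^ke^{2p\,\mathrm{width}}\le Ck^3(q(2\cosh p+2))^k\le Ck^3(0.95)^k$. Let $W$ be the
total width of the contours of length at least $r$ that surround a site of the window.
It follows that $\mu^0(e^{2pW})\le2$. Now let $\sigma$ realize the indicator of
$[0,1]\times[0,\epsilon]$. By \eqref{eq:typ} and planar duality, for all but $o(n^2)$
points $x$ of the rescaled rectangle, the square of side $2r$ centered at $x$ has a
horizontal nearest-neighbor plus crossing in layer $1$. Some contour surrounds this
crossing, so $W\ge n-o(n)$. Thus $2(1+\epsilon)\tau(e_1)\ge2p$ for every $\epsilon>0$.
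\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:pf}

Set $\fa=(e^m-1)\fa_0$. Until the last paragraph, we assume that no $\lambda e^{-mj}$
equals $\lambda_c$. After shifting $h_n$ by a constant, we may then assume that
$H:=h_n$ has $\lambda\in(\lambda_c,e^m\lambda_c)$, and treat all layers $H+j$ at once.
Note that $H=H_0+O(1)$.

\subsection{The variational problem}
The following is essentially the result of \cite{SS96}. We include a proof that applies
to any norm with the symmetries of the square.

\begin{lemma}\label{lem:var}
For $\lambda\ne\lambda_c$, the set $\cL(\lambda)$ is, up to null sets, the unique
minimizer of the energy $P_\tau(E)-\lambda|E|$ over $E\subset Q$.
\end{lemma}

\begin{proof}
For convex $E$, let $E_t=\{x:x+t\cW\subset E\}$. If $\lambda\ge2\tau(e_1)$, then
$Q_{1/\lambda}$ is a square of side $1-2\tau(e_1)/\lambda$. By Steiner's formula,
$Q_{1/\lambda}+\cW/\lambda$ has energy $e(\lambda)=|\cW|/\lambda-\lambda|Q_{1/\lambda}|$,
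which is negative exactly when $\lambda>\lambda_c$.

Let $t_0$ be the largest $t$ with $E_t\ne\emptyset$. Since $E_t+t\cW\subset E$, we have
$P_\tau(E_t)\le P_\tau(E)-2t|\cW|$. For $t\le t_0$, therefore,
\[
|E|-|E_t|=\int_0^tP_\tau(E_s)\,ds\le tP_\tau(E)-t^2|\cW|.
\]
If $t_0<1/\lambda$, take $t=t_0$ to see that the energy of $E$ is nonnegative. Otherwise
take $t=1/\lambda$ to see that it is at least $|\cW|/\lambda-\lambda|E_{1/\lambda}|$.

A general set can be approximated by unions of polygons. Taking convex hulls of
components, and merging hulls that intersect, does not increase the energy. So it
suffices to consider disjoint convex sets. Their sets $E_{1/\lambda}$ are disjoint
subsets of $Q_{1/\lambda}$, so the total energy is at least $\min\{0,e(\lambda)\}$, and
it is nonnegative if $\lambda<2\tau(e_1)$. Thus $\cL(\lambda)$ is a minimizer. By the
submodularity of $P_\tau$, any minimizer for $\lambda$ is contained in any minimizer for
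$\lambda'>\lambda$. Uniqueness follows, as $\cL(\cdot)$ is continuous away from
$\lambda_c$.
\end{proof}

\subsection{The reference measure}
Fix $K\ge1$, and set $h=H-K$ and $R=R_n$. Define the finite measures
\[
\nu=F_0^{-1}\one_\cF\,\mu_R^h,\qquad\hat\nu=F_0^{-1}F\,\mu_R^h,\qquad
\text{where }F_0=F(+)e^{-|R|\mu^h(\psi)}.
\]
They have the same marginal on and above the screen. The measure $\nu$ has a true floor,
while $\hat\nu$ has a density of at most $\exp(10n^{1+\kappa/5})$ with respect to
$\mu_R^h$. So the exceptional events in Lemmas~\ref{lem:typ} and~\ref{lem:loceq} are
negligible under $\hat\nu$ at speed $n$. Let $\sv$ denote the profile minus $h$. With
$\lambda_i=\lambda e^{m(K-i)}$, put
\[
\mathsf A(\sv)=\sum_{i\ge1}\lambda_i|\{\sv\ge i\}|,\qquad
\cE(\sv)=\sum_{i\ge1}P_\tau(\{\sv\ge i\})-\mathsf A(\sv).
\]
By Lemma~\ref{lem:var}, the unique minimizer of $\cE$ among nonnegative profiles
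supported in $Q$ is $\sv_\star=\sum_{i\le K}\one_{\cL(\lambda_i)}=(u_\star+K)_+$. The
sublevel sets of $\cE$ are compact in $L^1$.

Let $\epsilon_n\to0$ slowly. Let $\cO$ be the set of configurations that agree, over
$R\setminus Q_n$ and in the layers above $h$, with some typical configuration that has
$\int_{Q^c}|\sv|\le\epsilon_n$. This event depends only on spins outside the box of
$\mu_n$. By Lemma~\ref{lem:compare}, typical configurations in $\cO$ have $\sv_+\to0$
outside $Q$.

\begin{lemma}\label{lem:ref}
For every closed set $\mathcal C$ of nonnegative profiles,
\[
\limsup_{n\to\infty}\tfrac1n\log\hat\nu(\cO,\ \sv_+\in\mathcal C)\le
-\inf\{\cE(\sw):\sw\in\mathcal C\text{ is supported in }Q\}.
\]
If $\sw\ge0$ is bounded and has convex level sets in $Q$, then there are events
$A_n\subset\cO$ of typical configurations, on which $\sv\to\sw$, with
$\hat\nu(A_n)\ge e^{-n\cE(\sw)-o(n)}$.
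\end{lemma}

\begin{proof}
Let $B_n$ be the event that $\sigma$ is typical, $M=0$, and the screen is good. Then
$\mu_R^h(B_n)\ge\frac12$. By \eqref{eq:AD}, any event $A$ of typical configurations
satisfies
\begin{equation}\label{eq:clean}
\hat\nu(A)\le2\hat\nu(A\vee B_n),\qquad\mu_R^h(A)\le2\mu_R^h(A\vee B_n).
\end{equation}
On $A\vee B_n$ the screen is good. By Lemma~\ref{lem:compare}, a typical element of
$A\vee B_n$ has a profile within $Cn^{-\kappa}$ in $L^1$ of $\sv_+$ for some element of
$A$. Apply Lemma~\ref{lem:screen}, Lemma~\ref{lem:loceq} with $g=\psi/\bar\psi$, and
Proposition~\ref{prop:tilt}. As $n^{2-\kappa}\bar\psi=o(n)$, outside a negligible subset
of $A\vee B_n$ we get
\[
\log\frac F{F_0}=\sum_{x\in R}\big(\mu^h(\psi)-\mu^{u_\sigma(x)}(\psi)\big)+o(n)
=n\mathsf A(\sv_+)+o(n).
\]
The functional $\mathsf A$ is bounded and continuous on profiles supported in
$[-1,2]^2$. Both claims now follow from Proposition~\ref{prop:ldp} and Varadhan's lemma.
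For the second, take for $A$ events that realize $\sw$, and let $\epsilon_n$ decay slowly
enough.
\end{proof}

In particular $\nu(\cO)\ge e^{-n\cE(\sv_\star)-o(n)}$. Let $g$ be an increasing local
function, let $\varphi\ge0$ be continuous with compact support in $(0,1)^2$, and put
\[
\Xi_n=n^{-2}\sum_x\varphi(x/n)\,g(\theta_{(x,H)}\sigma),\qquad
\Xi_\star=\int\varphi(x)\,\mu^{u_\star(x)}(g)\,dx .
\]
For each $\epsilon>0$ there are $K_0$ and $c_0>0$ such that, for all $K\ge K_0$ and
large $n$,
\begin{equation}\label{eq:gap}
\nu\big(\cO,\ |\Xi_n-\Xi_\star|>\epsilon\big)\le e^{-n(\cE(\sv_\star)+c_0)}.
\end{equation}
It matters that $c_0$ does not depend on $K$. To prove \eqref{eq:gap}, choose $K_0$ so
that $u_\star>-K_0$ on the support of $\varphi$. By Lemma~\ref{lem:loceq}, the deviation
forces $\sv\vee(K-K_0)$ to differ from $\sv_\star\vee(K-K_0)$ on a set of measure bounded
below. The terms $i>K-K_0$ of $\cE$, which do not depend on $K$, then exceed their
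minimum by some $2c_0$. The other terms are at least their minimum. So
Lemma~\ref{lem:ref} gives \eqref{eq:gap}.

\subsection{The convergence to Dobrushin states}
We show that $\Xi_n\to\Xi_\star$ in probability under $\mu_n$. By monotonicity in the
boundary condition, $\nu(\cdot\mid\cO)$ dominates $\mu_n$ in the box. So
\eqref{eq:gap} yields $\mu_n(\Xi_n>\Xi_\star+\epsilon)\to0$. The lower bound takes two
steps.

\smallskip\noindent\textbf{I. The lower layers are close to the plus phase.}
Let $\zeta(\ell)$ be the ratio of the partition functions in $Q_n\times\llb1,\ell\rrb$
with boundary conditions $\omega^0$ and plus. Then $q^{n^2}\le\zeta(\ell)\le1$, so some
$n'\in[n/2,n]$ has $\zeta(n'+1)\le e^{3\beta n}\zeta(n')$. Let $\mu_n'$ and $\mu_n^+$ be
the measures in $Q_n\times\llb1,n'\rrb$ with these two boundary conditions. Since
$\mu_n$ dominates $\mu_n'$, it suffices to prove the lower bound for $\mu_n'$. Put
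$\delta(w)=\mu_n^+(\sigma_w)-\mu'_n(\sigma_w)$.

Apply Lemma~\ref{lem:influence} with $\Lambda=Q_n\times\llb0,n'\rrb$, with
$\eta=\omega^{-1}$, and with $S$ the layer $0$. Its left side is
$4\beta n+\log(\zeta(n'+1)/\zeta(n'))\le7\beta n$. Take
$\Gamma=\{(x,z)\in\Lambda:z<z(x)\}$ for any function $z:Q_n\to\llb1,H\rrb$. If
$z(\cdot)$ is defined and constant within distance $2r$ of $x$, then the bracket at
$v=(x,z(x)-1)$ is $\mathsf m_{z(x)-1}-\mathsf m_{z(x)}+O(e^{-r})$. By
Lemma~\ref{lem:chi}, summing over such $x$,
\begin{equation}\label{eq:deficit}
\sum_xe^{-mz(x)}\,\delta(x,z(x))\le C_\beta n .
\end{equation}

Let $\eta_K=\rho e^{-mK}$, with $\rho>0$ to be chosen. Let $U_K$ be the strip of those
$x\in Q_n$ whose distance to $Q_n^c$ is between $\eta_Kn$ and $2\eta_Kn$. Set
\[
a_K=\max_{1\le z\le H}e^{-mz}\sum_{x\in U_K}\delta(x,z).
\]
The strips are macroscopically separated, so in \eqref{eq:deficit} we may use the
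maximizing $z$ on a neighborhood of each. Hence, for any fixed $K_1$, some
$K\in[K_0,K_0+K_1]$ has $a_K\le C_\beta n/K_1$. Passing to a subsequence, we may assume
that this $K$ does not depend on $n$.

\smallskip\noindent\textbf{II. Exchanging inside the strip.}
Let $\sw$ be $\sv_\star$ contracted by the factor $1-6\eta_K$ about the center of $Q$. It
vanishes within distance $3\eta_K$ of $\partial Q$. Moreover
$\cE(\sw)\le\cE(\sv_\star)+12\eta_K\sum_{i\le K}\lambda_i$. Choose $\rho$, independently
of $K$, so that this is at most $\cE(\sv_\star)+c_0/3$ and the strips stay away from the
support of $\varphi$. Let $A_n$ be the events given by Lemma~\ref{lem:ref} for $\sw$.

Couple $\sigma\sim\mu_n'$, $\sigma^+\sim\mu_n^+$ and $\sigma^\flat\sim\mu_R^h$ so that
$\sigma\le\sigma^+$ and $\sigma^\flat\le\sigma^+$. Independently, take
$\sigma'$ from $\nu$ and $\hat\sigma'$ from $\hat\nu$, equal on and above the screen. Let
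$\Delta$ be the set of sites with $z\le h$ at which $\sigma<\sigma^+$. Since
$e^{mh}\le C_\beta ne^{-mK}$, for every $L\ge1$,
\[
\bE\sum_{(x,z)\in\Delta,\ x\in U_K}(L+h-z)^3\le CL^3e^{mh}a_K
\le\frac{C_\beta L^3}{\rho K_1}\,\eta_Kn^2 .
\]
With probability at least $1-K_1^{-1/2}-o(1)$, the sum is at most $K_1^{1/2}$ times this
bound and $M(\sigma^\flat)=0$. Restrict to this event, to $\hat\sigma'\in A_n$, and to
the event that $(\sigma^\flat,\hat\sigma')$ is typical. The last restriction removes a
negligible mass.

Consider $\cD=\{\sigma<\sigma'\}$, which lies above the floor. A site of $\cD$ with
$z\le h$ is wrong for $\sigma^\flat$ or lies in $\Delta$. A site with $z>h$ is wrong for
$\hat\sigma'$ or has $z\le u_{\hat\sigma'}(x)$. So Lemma~\ref{lem:few} applies to $\cD$
and the pair $(\sigma^\flat,\hat\sigma')$, with $U$ the middle third of $U_K$. Its second
term is $o(n^2)$, because $\sw$ vanishes on the strip. As in \eqref{eq:section}, there is
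a prism $B$ standing on the floor, with sides in the strip and height less than $n/2$,
for which
\[
N_B\le C_\beta\Big(e^{-L}+\frac{L^3}{\rho K_1^{1/2}}\Big)n+o(n)\le\frac{c_0n}{6\beta},
\]
provided that $L$, and then $K_1$, are large.

Now exchange $\sigma$ and $\sigma'$ in $B$. With conditional probability at least
$e^{-c_0n/3}$, we have $\tilde\sigma'\le\sigma$ on the spins that determine $\Xi_n$.
Also $\tilde\sigma'\in\cO$, since nothing changes outside $B$. Write
$p_n=\mu_n'(\Xi_n<\Xi_\star-\epsilon)$. If $p_n\ge2K_1^{-1/2}$ along the subsequence,
Lemma~\ref{lem:swap} gives
\[
\nu\big(\cO,\ \Xi_n<\Xi_\star-\epsilon\big)\ge e^{-c_0n/3-o(n)}\,\hat\nu(A_n)
\ge e^{-n(\cE(\sv_\star)+2c_0/3)-o(n)},
\]
which contradicts \eqref{eq:gap}. As $K_1$ is arbitrary, $p_n\to0$.

\smallskip
Thus $\Xi_n\to\Xi_\star$ in probability under both $\mu_n$ and $\mu_n'$. By linearity,
this holds for every local $g$. To remove the averaging, let $g$ be increasing. The
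expectation of $g\circ\theta_{(x_n,H)}$ increases with the box. So it is bounded above by
its average over the sites within distance $\epsilon n$ of $x_n$ in a concentric box of
side $(1+4\epsilon)n$, and below by the same average in a box of side $(1-4\epsilon)n$.
These boxes have parameters $(1\pm4\epsilon)\lambda$. If $x$ is on none of the limit
curves and $\epsilon$ is small, both averages tend to $\mu^{u_\star(x)}(g)$. This proves
Theorem~\ref{thm:1}(b).

\subsection{The convergence of the level lines}
Fix $j\in\Z$ and $\epsilon>0$, and set $z=H+j$ and $\cL=\cL(\lambda e^{-mj})$. For a
closed square $D\subset(-1,2)^2$, let $\mathcal P^\pm$ be the event that layer $z$
contains a plus, respectively minus, path of diameter at least $\epsilon n$ over $nD$. By
Lemma~\ref{lem:path}, $\mu^z(\mathcal P^-)$ and $\mu_R^{z-1}(\mathcal P^+)$ are at most
$e^{-c\epsilon n}$.

\begin{lemma}\label{lem:finger}
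If $D$ lies in the interior of $\cL$, then $\mu_n(\mathcal P^-)\to0$. If $D$ is disjoint
from $\cL$, then $\mu_n(\mathcal P^+)\to0$.
\end{lemma}

\begin{proof}
For the first claim, it suffices to consider $\sigma\sim\mu_n'$. Take an independent
$\sigma'\sim\mu^z$ and a slightly larger square $D'$ in the interior of $\cL$. We show
that the mean number of large sites over $nD'$, up to height $n/2$, is $o(n^2)$. Fix a
large $K$.

A large site at distance $d>K$ below layer $H$ starts a minus path of $\sigma$ of
diameter $d/2$. So either $\sigma^+$ has such a path, or $\sigma<\sigma^+$ somewhere
within distance $d/2$. By Lemma~\ref{lem:path} and \eqref{eq:deficit}, these sites
contribute at most $C_\beta n^2\sum_{d>K}(e^{-d}+d^3e^{-md/2})$. A large site at distance
$d>K$ above layer $H$ starts a plus path of $\sigma'$ of diameter $(d/2)\wedge r$. These
sites contribute at most $Cn^2e^{-K}+o(n^2)$. In each of the remaining $2K+1$ layers, the
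probability, given $\sigma$, that a site has a $\cD$-component of diameter at least $L$ is
a decreasing local function of $\sigma$. Since $u_\star\ge j$ on $D'$, the convergence of
$\Xi_n$ and Lemma~\ref{lem:path} bound its average by $q^{cL}+o(1)$. Let $L\to\infty$ and
then $K\to\infty$.

So with high probability some prism standing on the floor around $nD$ has $N_B=o(n)$. The
exchange moves a minus path of $\sigma$ to $\tilde\sigma'$. Hence
$\mu_n'(\mathcal P^-)\le o(1)+e^{o(n)}\mu^z(\mathcal P^-)\to0$.

For the second claim, take $K$ with $i:=z-1-h\ge0$. Since $\mathcal P^+$ is increasing,
it suffices to show that $\nu(\mathcal P^+\mid\cO)\to0$. Suppose not. By
Lemma~\ref{lem:ref} and the uniqueness of $\sv_\star$, a subset of $\mathcal P^+$ on which
$\sv_+\to\sv_\star$ has $\hat\nu$-mass at least $e^{-n\cE(\sv_\star)-o(n)}$, along a
subsequence. By \eqref{eq:clean} and the formula for $F/F_0$, there are events contained
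in $\mathcal P^+$ that realize $\sv_\star$ under $\mu_R^h$. Apply \eqref{eq:AD} to these
events and to flat configurations of $\mu_R^{z-1}$. Since
$J(\sv_\star)=J(\sv_\star\wedge i)+J(\sv_\star\vee i)$ by Proposition~\ref{prop:ldp}, we
obtain events contained in $\mathcal P^+$ that realize $\sv_\star\vee i$ under
$\mu_R^{z-1}$.

This profile equals $i$ near $D$. Exchange with an independent flat sample of
$\mu_R^{z-1}$ in a prism around $nD$, as in the proof of \eqref{eq:loc}. At a cost of
$e^{o(n)}$, the plus path moves to the flat sample and both profiles are unchanged. Hence
\[
e^{-nJ(\sv_\star\vee i)-o(n)}\le
e^{-nJ(\sv_\star\vee i)+o(n)}\,\mu_R^{z-1}(\mathcal P^+),
\]
a contradiction.
\end{proof}

A level line is bordered by a plus path and by a minus path. Cover the complement in $Q$
of a small neighborhood of $\partial\cL$ by finitely many squares. By
Lemma~\ref{lem:finger}, with high probability every macroscopic level line at height $z$
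stays within distance $\epsilon n$ of $n\partial\cL$, and there is none if
$\cL=\emptyset$. If $\cL\ne\emptyset$, no minus path crosses a thin annulus just inside
$n\partial\cL$, so this annulus contains a plus circuit. The plus component of the circuit
stays near $n\cL$. Its outer boundary thus lies on a level line at Hausdorff distance at
most $\epsilon n$ from $n\partial\cL$.

Finally, suppose that $\lambda\neq\lambda_c$, but $\lambda e^{-mj}=\lambda_c$ for some
$j\neq0$. The events $\mathcal P^\pm$ are monotone, so we may compare $\mu_n$ with the
measures in concentric boxes of side $(1\pm\epsilon')n$, for which no layer is critical.
Since $\cL(\cdot)$ is continuous at $\lambda$, Lemma~\ref{lem:finger} remains valid for
layer $h_n$. This completes the proof of Theorem~\ref{thm:1}(a). \qed

\end{document}
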